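\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
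\DeclareMathOperator{\KS}{KS}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{The scarcity of crystalline lifts modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of crystalline lifts of representations $\Gal(\Qpbar/\Qp)\to\GL_n(\Z/p^m)$. For $m=1$ such lifts always exist. We prove that if $n\ge3$ then, among the representations which lift to $\Zp$, the proportion having a crystalline lift of any weight tends to zero as $m\to\infty$. The same holds for lifts of any tame type and, if $p>n+1$, for arbitrary de Rham lifts. Equivalently, although the crystalline points of a local deformation space are Zariski dense, almost no $\Zp$-point is a $p$-adic limit of them.
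\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $G=\Gal(\Qpbar/\Qp)$. In this paper we show that in dimension $n\ge3$ the existence of Serre weights is special to low precision: when $m$ is large, almost every representation $G\to\GL_n(\Zp)$ has a reduction modulo $p^m$ which admits no crystalline lift, of any weight.

The generalisations of the weight part of Serre's conjecture \cite{Ser87} describe the weights of a mod $p$ Galois representation by means of local lifts. These are crystalline lifts in \cite{BDJ10} and \cite{GHS18}, and lifts of tame type in the work of Gee and Savitt \cite{GS11} on quaternion algebras ramified at $p$. Emerton and Gee \cite{EG23} proved that crystalline lifts exist for every local mod $p$ representation, and Bhatt, Gee and Kisin \cite{BGK26} have recently given general constraints on their weights. It is natural to ask for a similar theory modulo $p^m$; see \cite{KRW16} and \cite{TW17} for such questions about modular forms. The first local problem is to decide whether lifts exist at all. Letting $m$ vary, this is the problem of the $p$-adic closure of the crystalline points in a deformation space.

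Several results suggest that this closure should be large. The crystalline points are Zariski dense, by a series of papers which begins with the infinite fern of \cite{GM98} and includes \cite{Col08}, \cite{Kis10}, \cite{Che13}, \cite{Nak14} and \cite{BIP23b}. Every torsion representation is a quotient of a crystalline lattice of some larger rank \cite{GL20}. The theorems which describe limits of crystalline or semistable representations (\cite{Ber04}, \cite{Liu07}, \cite{Gao19}) assume that the weights are bounded or grow slowly, and we have found no result in the literature on the measure of the closure when the weights are unrestricted.

Our main result (Theorem \ref{thm:main}) is the following. Let $N_m$ be the number of continuous homomorphisms $G\to\GL_n(\Z/p^m)$ which lift to $\GL_n(\Zp)$. Let $N'_m$ be the number of these which have a lift to $\GL_n(\Zpbar)$ that becomes semistable over a tamely ramified extension. \emph{Then for every prime $p$ and every $n\ge3$ we have}
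\[
\lim_{m\to\infty}N'_m/N_m=0 .
\]
\emph{If $p>n+1$, this remains true when $N'_m$ counts the representations having any de Rham lift.} There is no restriction on the Hodge--Tate weights or the coefficient field of the lift, and none on the residual representation. So for $p>n+1$, almost none of these representations is the reduction of an $n$-dimensional representation coming from geometry.

The obstruction comes from the differential equation which Berger \cite{Ber02} attaches to a $(\varphi,\Gamma)$-module. For a limit of crystalline representations its solutions converge on the largest possible discs. This allows us to extend it inwards as far as the circle containing the points $\zeta_p-1$. There, for almost every limit, it is a Fuchsian system on $\PP^1$ with three singular points. Such a system has $(n-1)(n-2)$ accessory parameters, and this is where the hypothesis $n\ge3$ enters. The condition on the radii of convergence says that the system is an $N$-fold Frobenius pullback for every $N$. But Frobenius pullback multiplies the symplectic form on the space of accessory parameters by $p$, so it contracts volume, and the systems in question form a null set.

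The main technical difficulty is that the passage to a Fuchsian system requires certain exponents to have non-Liouville differences, and there is no reason for this to hold at every limit. We show that it holds almost everywhere. For this we use normal forms which are valid only to a finite precision, together with a transversality argument.

We rely on the theory of $p$-adic differential equations due to Dwork, Robba, Christol and Mebkhout (\cite{DR80}, \cite{CD94}, \cite{CM97}), for which our reference is \cite{Ked10}. The question of which accessory parameters give convergent solutions goes back to Dwork (see \cite{Dwo90}), and the action of Frobenius on moduli of connections is central to Mochizuki's work \cite{Moc96}. Our approximate normal forms are modelled on the almost reducibility of quasi-periodic systems \cite{Eli92}.

The paper is organised as follows. Section \ref{sec:notation} fixes notation and recalls what we need about differential modules. In section \ref{sec:necessary} we find a necessary condition for a representation to be a limit, and in section \ref{sec:descent} we use it to extend the $(\varphi,\Gamma)$-module inwards. Section \ref{sec:fuchsian}, which makes no use of Galois representations, contains the volume estimate. The exponents are studied in section \ref{sec:exponents}, and the main theorem is proved in section \ref{sec:main}.

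\section{Notation and assumptions}\label{sec:notation}

\subsection{Galois representations}
Throughout, $n\ge3$, $|p|=p^{-1}$ and $v(p)=1$. We write $\|j\|$ for the archimedean absolute value of an integer $j$. The letters $c,C$ denote positive constants, which may change from line to line.

Let $X$ be the compact set of continuous homomorphisms $G\to\GL_n(\Zp)$. It is the union of the sets of $\Zp$-points of finitely many universal lifting rings, whose generic fibres are normal of dimension $2n^2$ by \cite{BIP23a}. The smooth locus $X^\circ\subset X$ is the set of $\rho$ with $H^2(G,\ad\rho)=0$. It is a $\Qp$-analytic manifold of dimension $2n^2$, and it contains the trivial representation. We say that a subset of $X$ is \emph{null} if it has Haar measure zero in each chart of $X^\circ$.

\begin{defn}\label{defn:limit}
If $p>n+1$, a representation $G\to\GL_n(\Zpbar)$ is called \emph{allowed} if it is de Rham. If $p\le n+1$, it is called allowed if it becomes semistable over a tamely ramified extension. A point of $X$ is a \emph{limit} if for every $m$ it is congruent modulo $p^m\Zpbar$ to an allowed representation.
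\end{defn}

\subsection{Differential modules}
Let $F$ be a complete extension of $\Qp$, let $w\in F$ and $r>0$, and let $L$ be the completion of $F(z)$ for the Gauss norm with centre $w$ and radius $r$. Put $\theta=(z-w)\,d/dz$. Let $M$ be a differential module of rank $n$ over $L$. Choose a basis, and let $N$ and $N_k$ be the matrices of $\theta$ and of $\binom{\theta}{k}=(z-w)^k(d/dz)^k/k!$. We set
\[
I(M)=\limsup_{k\to\infty}k^{-1}\log\max(1,|N_k|),
\]
so that the generic radius of convergence of $M$ is $r\exp(-I(M))$. If $M$ comes from a connection without singularities on the open disc $|z-w|<r$, then by the maximum principle its solutions at $w$ converge at least this far.

\begin{prop}\label{prop:facts}
\begin{enumerate}
\item For $k\ge1$ we have $|N_k|\le Ck^{n-1}\exp(kI(M))$, where $C$ depends only on $n$, $p$ and an upper bound for $|N|$.
\item For a connection without singularities on an annulus, $I$ is a continuous, convex, piecewise affine function of $\log r$ with slopes in $\frac1{n!}\Z$.
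\item Let $w=0$ and $f(z)=z^p$. Pullback by $f$ is an equivalence from modules with $I<\frac{p}{p-1}\log p$ at radius $r^p$ to modules with $I<\frac1{p-1}\log p$ at radius $r$, and it divides $I$ by $p$. Its inverse takes invariants for the action of $\mu_p$ given by Taylor series.
\item If $I(M)>\frac1{p-1}\log p$, then $I(M)-\frac1{p-1}\log p\in\frac1l\log|L^\times|$ for some $1\le l\le n$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the Dwork--Robba theorem \cite[Thm.~18.2.1]{Ked10}, applied on the generic disc of convergence. The others are \cite[Thm.~11.3.2, Thm.~10.4.2, Cor.~6.5.4]{Ked10}.
\end{proof}

\begin{lem}\label{lem:holder}
If $M$ and $M'$ have matrices with $|N-N'|\le\eps\le1$, then $|I(M)-I(M')|\le C\eps^{1/(2n-1)}$, where $C$ depends only on $n$, $p$ and a bound for $|N|$.
\end{lem}

\begin{proof}
Let $0<\nu\le1$. Apply Proposition \ref{prop:facts}(1) to $M$ and its dual. On the generic disc of radius $r\exp(-I(M)-\nu)$, the solution matrix of $M$ and its inverse are then bounded by $C\nu^{1-n}$. Use this matrix to change basis in $M'$, and rescale the disc to have radius $1$. The new matrix of $d/dz$ is bounded by $\eps'=C\eps\nu^{2-2n}$. So the $k$th coefficient of a normalised solution is at most $\prod_{j\le k}\max(1,\eps'/|j|)\le\exp(Ck\eps')$. Thus $I(M')\le I(M)+\nu+C\eps'$. Take $\nu=\eps^{1/(2n-1)}$, and use symmetry.
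\end{proof}

Now let $M$ be a differential module over $\Qp$ on a closed annulus centred at $0$, with basis $e_1,\dots,e_n$, and suppose that $I=0$ at every radius. Let $q$ be a power of $p$. Let $g$ be a function on $\Zp$ which is analytic and bounded by $1$ on each rigid disc $|x-j|\le|q|$, $j\in\Z$. By Amice's theorem its Mahler coefficients satisfy $|g_k|\le|\lfloor k/q\rfloor!|$. So by Proposition \ref{prop:facts}(1) the operator $g(\theta)=\sum_kg_k\binom\theta k$ is defined, is multiplicative in $g$, and satisfies
\begin{equation}\label{eq:calculus}
|g(\theta)|\le Cq^{n-1}.
\end{equation}
Let $P_{j,q}$ be the projector attached to the characteristic function of $j+q\Zp$. These are the isotypic projectors for the action of $\mu_q$ by the Taylor series $\zeta^\theta$, so they define a $\Z/q$-grading which is compatible with tensor products.

Each $P_{j,q}$ is a sum of $p$ projectors $P_{j',pq}$. We can therefore choose $a=(a_1,\dots,a_n)\in\Zp^n$ digit by digit so that, for every $q$, the constant term of
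\begin{equation}\label{eq:exponent}
(P_{a_1,q}e_1\wedge\dots\wedge P_{a_n,q}e_n)/(e_1\wedge\dots\wedge e_n)
\end{equation}
has absolute value at least $1$. We always take the lexicographically first digits which work. Then $a$ is an exponent of $M$ in the sense of Christol and Mebkhout \cite[\S13.5]{Ked10}.

We say that $a$ is \emph{non-resonant} if for all $i\ne k$ we have $a_i-a_k\notin\Z$ and $v(a_i-a_k-j)=o(\|j\|)$ as $j\to\pm\infty$ in $\Z$. In that case the $p$-adic Fuchs theorem \cite[Thm.~13.6.1]{Ked10} says that on the interior of the annulus $M$ has a basis on which $\theta$ acts by $\diag(a)$. The kernel and the cokernel of $\theta$ on $\End M$ then both consist of the constant diagonal matrices.

\section{A necessary condition}\label{sec:necessary}

Let $\pi$ be the coordinate on the open unit disc. As usual $\varphi(\pi)=(1+\pi)^p-1$, and $\gamma\in\Gamma=\Zp^\times$ acts by $\gamma(\pi)=(1+\pi)^\gamma-1$. Put $\Gamma_1=1+p\Zp$ and $r_1=p^{-1/(p-1)}$. Let $Z=\{\zeta-1:\zeta\in\mu_{p^\infty}\}$ be the zero set of $t=\log(1+\pi)$. Points and discs may be defined over any complete extension of $\Qp$, and $\delta(w)$ denotes the distance from a point $w$ to $Z$. If $1+w=\zeta(1+\xi)$ with $\zeta\in\mu_{p^\infty}$ and $|\xi|\le r<1$, then for $\gamma\in\Gamma_1$ we have
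\begin{equation}\label{eq:move}
\frac{1+\gamma w}{1+w}=\zeta^{\gamma-1}(1+\xi)^{\gamma-1},\qquad
|(1+\xi)^{\gamma-1}-1|\le\max(p^{-1},r^{p-1})|\xi| .
\end{equation}

Fix a limit $y\in X^\circ$, and a closed rigid polydisc $B$ over $\Qp$ which is a neighbourhood of $y$ in the generic fibre of its lifting ring. We shall shrink $B$ finitely many times. Let $\Sigma$ be the closed set of limits in $B(\Qp)$. Our goal is to show that $\Sigma$ is null.

By \cite{BC08} (see also \cite[Thm.~2.2.17]{KPX14}), the universal representation gives a $(\varphi,\Gamma)$-module $D$ on $B\times\{s\le|\pi|<1\}$ for some $s<1$. The derivative $\nabla$ of the action of $\Gamma$ defines a connection $\nabla\otimes dt/t$ with logarithmic poles along $Z$. For $x\in B$ and $w\notin Z$, let $I_x(w)$ be the invariant $I$ of $D_x$ for the Gauss norm with centre $w$ and radius $\delta(w)$. Write $I_x[r]$ for the invariant with centre $0$ and radius $r$; it equals $I_x(w)$ for a generic point $w$ of absolute value $r$.

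Over a given closed annulus, $D$ is free locally on $B$. We have $(\pi-w)\,d/d\pi=((\pi-w)t'/t)\nabla$, and $(\pi-w)t'/t$ has absolute value at most $1$ for every Gauss norm with centre $w$. So by Lemma \ref{lem:holder}, $I_x(w)$ is continuous in $x$, uniformly for $w$ in the annulus.

Suppose that $\sup I_x(w)<\log(1/\kappa)$, and that $w\mapsto w'$ is an analytic map with $|w'-w|\le\kappa\delta(w)$. Then parallel transport from $w$ to $w'$ is analytic in $x$ and $w$, even at the points of $Z$. Indeed, by Proposition \ref{prop:facts}(1) the terms of its Taylor series are bounded away from $Z$, hence holomorphic, and they tend uniformly to zero.

\begin{defn}\label{defn:dwork}
A $(\varphi,\Gamma)$-module on $\{s\le|\pi|<1\}$ is a \emph{Dwork module} if it has a $\Gamma_1$-invariant basis over $\Gamma_1\Delta$ for every open disc $\Delta$ in this annulus which does not meet $Z$. Equivalently, $I(w)=0$ for all $w$, and $\gamma\in\Gamma_1$ acts by parallel transport at each $w$ with $|\gamma w-w|<\delta(w)$.
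\end{defn}

\begin{prop}\label{prop:dwork}
If $s$ is close enough to $1$, then $D_x$ is a Dwork module for every $x\in\Sigma$.

Moreover, whenever $D_y$ is a Dwork module, the following holds for each $\kappa<1$ and each closed annulus in its domain. After shrinking $B$, we have $\sup I_x(w)<\log(1/\kappa)$ for $x\in B$ and $w$ in the annulus, and $\gamma\in\Gamma_1$ acts on $D$ by parallel transport wherever $|\gamma w-w|\le\kappa\delta(w)$.
\end{prop}

\begin{proof}
We begin with the radii. Since $\nabla$ commutes with $\varphi$, it has bounded matrices in the iterated Frobenius pullbacks of a fixed basis. The Gauss norm of $t$ tends to infinity as $r\to1$. Comparing with the trivial module by Lemma \ref{lem:holder}, we see that $I_x[r]\to0$ as $r\to1$, uniformly in $x$. Since $|\varphi(\pi)-\pi^p|\le|p|$, for $r$ close to $1$ the pullbacks by $\varphi$ and by $\pi\mapsto\pi^p$ are isomorphic. So after increasing $s$, Proposition \ref{prop:facts}(3) gives
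\begin{equation}\label{eq:homog}
I_x[r^{1/p}]=I_x[r]/p\qquad(x\in B,\ r\ge s).
\end{equation}

Let $x\in B(\Qpbar)$ be de Rham. By \cite[\S5]{Ber02}, $D_x$ has a full set of formal meromorphic solutions at the points of $Z$ near the boundary. As $\varphi$ is \'etale, the same is true at all its singular points. Thus $D_x[1/t]$ contains a lattice on which the connection has no singularities, and $I_x[r]$ is convex in $\log r$. By \eqref{eq:homog} it follows that $I_x[r]=\beta_x\log(1/r)$, where $\beta_x\in\frac1{n!}\Z$. If $\beta_x=0$, the lattice is trivial on each disc $|\pi-w|<|w|$, and so $I_x(w)=0$ for all $w$.

Suppose that $x$ becomes semistable over a tame extension. By \cite[Thm.~3.6]{Ber02}, $D_x$ acquires a $\Gamma_1$-invariant basis near the boundary after extending scalars and adjoining $t^{-1}$, $\log\pi$ and a root of $\pi$ of order prime to $p$. These functions have analytic branches on the generic disc of radius $r$. The branches are compatible with $\Gamma_1$, because $\gamma(\pi)/\pi$ is a principal unit. Hence $\beta_x=0$, and $\Gamma_1$ acts by parallel transport on these discs.

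Now let $x\in\Sigma$ be the limit of allowed points $x_j$. By continuity the $\beta_{x_j}$ are eventually equal to some $\beta$, and $I_x[r]=\beta\log(1/r)$. We claim that $\beta=0$, which we need only check if $p>n+1$. If $\beta>0$, choose $r$ close to $1$ with $\log r/\log p$ irrational, and choose $h$ with
\[
\tfrac1{p-1}\log p<p^h\beta\log(1/r)<\tfrac p{p-1}\log p .
\]
Apply Proposition \ref{prop:facts}(3) $h$ times, and then part (4). Since $x$ is defined over $\Qp$, we find some $l\le n$ with
\[
l\bigl(p^h\beta\log(1/r)-\tfrac1{p-1}\log p\bigr)\in\Z\log p+\Z\log r .
\]
So $p-1$ divides $l$, a contradiction. Thus $\beta=0$, and by continuity $I_x(w)=0$ for all $w$.

It remains to treat the action of $\Gamma_1$. Let $x\in B(\Qp)$ satisfy $I_x=0$, fix a closed annulus, and take $\kappa$ close to $1$. On a small polydisc $B'$ about $x$ we have $\sup I<\log(1/\kappa)$. By \eqref{eq:move}, the region $\Omega_\gamma$ where $|\gamma w-w|\le\kappa\delta(w)$ is obtained from the annulus by removing the open discs with centre $\zeta-1$ and radius $|\zeta^{\gamma-1}-1|/\kappa\le|\zeta-1|$. It is therefore connected, and it contains every subannulus $\cA_0$ centred at $0$ which does not meet $Z$.

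On $B'\times\Omega_\gamma$ the action of $\gamma$ differs from parallel transport by a horizontal automorphism $g_\gamma$. On $B'\times\cA_0$ the map $\gamma\mapsto g_\gamma$ is a homomorphism. Its kernel is open, since for $\gamma$ near $1$ both operators equal $\exp(\log\gamma\cdot\nabla)$. So $g_\gamma$ has $p$-power order, and its characteristic polynomial is constant, with coefficients in $\Qp$. If $p>n+1$ this forces $g_\gamma=1$. For any $p$, it shows that $g_\gamma=1$ as soon as this holds on a single fibre. If $p\le n+1$ and $x\in\Sigma$, such a fibre is given by $x_j$ for large $j$. Indeed $I_{x_j}=0$, so on this fibre $g_\gamma$ is defined on arbitrarily large annuli, and it is trivial near the boundary. This proves the first assertion. The second follows by using the fibre at $y$.
\end{proof}

\section{Descent to the first circle}\label{sec:descent}

\subsection{Extending the module}
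The map $\varphi$ is a Galois covering whose group $\mu_p$ acts by $1+\pi\mapsto\zeta(1+\pi)$. Far enough from the origin, this action is locally close to that of $\Gamma_1$.

\begin{lem}\label{lem:cover}
Let $\sigma\in\mu_p$. A closed annulus in $\{r_1<|\pi|<1\}$ has a finite cover by affinoids which are stable under $\Gamma_1$ and $\mu_p$, and on each of which $|\sigma w-\gamma w|\le\kappa\delta(w)$ for some fixed $\gamma\in\Gamma_1$ and $\kappa<1$.
\end{lem}

\begin{proof}
Choose $\delta_0\in p^{\Q}$ strictly between $r_1$ and the inner radius. Where $\delta(w)\ge\delta_0$ we take $\gamma=1$, since $|\sigma w-w|\le r_1$. The region $\delta(w)\le\delta_0$ is a union of discs about points $\zeta-1$, where $\zeta$ has order $p^i\ge p^2$. Group these discs according to $i$ and $\zeta^{p^{i-1}}$. Take $\gamma\equiv1\pmod{p^{i-1}}$ with $\zeta^{\gamma-1}=\sigma$, and apply \eqref{eq:move}.
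\end{proof}

\begin{prop}\label{prop:descent}
After shrinking $B$, the module $D$ extends to $B\times\{s\le|\pi|<1\}$ for some $s$ with $r_1^p<s<r_1$, with $\varphi^*D\cong D$ for $|\pi|\ge s^{1/p}$, in such a way that $D_x$ is still a Dwork module for each $x\in\Sigma$.
\end{prop}

\begin{proof}
We may assume that the original $s$ has $s^{p^i}\ne r_1$ for all $i$. By induction it is enough to replace $s$ by $s^p$ when $s>r_1$. Fix a closed annulus $s\le|\pi|\le s'$ with $s'>s^{1/p}$. Take $\kappa$ as in Lemma \ref{lem:cover}, and shrink $B$ as in Proposition \ref{prop:dwork}.

If $|w'-\gamma w|\le\kappa\delta(w)$ for some $\gamma\in\Gamma_1$, we identify the fibres of $D$ at $w$ and $w'$ by applying $\gamma$ and then parallel transport. By Proposition \ref{prop:dwork} this does not depend on $\gamma$. These identifications are transitive and compatible with $\Gamma$. They are also compatible with $\varphi$: since $\varphi^{-1}(Z)=Z$, Schwarz's lemma shows that $|w'-w|\le\kappa\delta(w)$ implies $|\varphi w'-\varphi w|\le\kappa\delta(\varphi w)$.

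Taking $w'=\sigma w$ gives an action of $\mu_p$ on $D$, which is analytic by Lemma \ref{lem:cover}. Where $|\pi|\ge s^{1/p}$, compatibility with $\varphi$ shows that it is the action coming from $\varphi^*D\cong D$. It is compatible with $\Gamma$ and with $\Gal(\Qp(\mu_p)/\Qp)$, so descent along $\varphi$ gives the required extension.

If $x\in\Sigma$ and $\Delta$ is a maximal open disc not meeting $Z$, then $\Gamma_1\Delta$ is stable under $\mu_p$. By construction a $\Gamma_1$-invariant basis of $D_x$ over it is also $\mu_p$-invariant. It therefore descends, and the extension is a Dwork module.
\end{proof}

\subsection{The three-point picture}
Let $\cA$ be a closed annulus of positive width in $\{s\le|\pi|<r_1\}$. Put $\cA'=\varphi^{-1}(\cA)$, and let $\cU$ be the smallest closed annulus containing $\cA$ and $\cA'$. The points of $Z$ in $\cU$ are the $\zeta-1$ with $\zeta$ of order $p$.

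The group $\mu_{p-1}\subset\Gamma$ acts linearly in a suitable coordinate on the disc, and it permutes these points simply transitively. From now on we pass to the quotient by $\mu_{p-1}$, keeping the names $\cA$, $\cA'$, $\cU$ and $\varphi$. We choose the coordinate $z$ on the quotient over $\Qp$ so that the singular point is $z=1$. Thus $\cA\subset\{|z|<1\}$ and $\cA'\subset\{|z|>1\}$, and on $\cA'$ we have
\begin{equation}\label{eq:phi}
\varphi^*z=\mathrm{const}\cdot z^p(1+\psi),\qquad|\psi|<1 .
\end{equation}

The module $D$ descends to a module $\cM$ on $B\times\cU$. It has a connection $\nabla$ whose only pole is a logarithmic one at $z=1$, and a horizontal isomorphism $\varphi^*\cM\cong\cM$ over $\cA'$. The residue at $z=1$ is the Sen operator. Shrinking $B$, we fix a basis $e$ of $\cM$.

For $x\in\Sigma$, the module $\cM_x$ has $I=0$ at all radii about $0$, and at all radii less than $1$ about $1$. Letting the latter radii tend to zero and using Lemma \ref{lem:holder}, we see that the Sen weights $\lambda_i(x)$ lie in $\Zp$, because $(z-1)^\lambda$ has $I=0$ only for $\lambda\in\Zp$.

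Let $\g=\End\cM_x$ and $\Omega=\Omega^1(\log\{1\})$. Let $\cC_x$ be the total complex for $\nabla$ and $\varphi-1$,
\[
\g(\cU)\longrightarrow(\g\otimes\Omega)(\cU)\oplus\g(\cA')\longrightarrow(\g\otimes\Omega)(\cA').
\]
Let $T=\Qp^{2n^2}$ be the tangent space of $B$. Differentiating the matrices of $\nabla$ and $\varphi$ gives a map from $T$ to the $1$-cocycles of $\cC_x$, whose first component we call $\KS$.

\begin{prop}\label{prop:exact}
After shrinking $B$, the sequence $T\oplus\cC^0_x\to\cC^1_x\to\cC^2_x\to0$ is exact for all $x\in B(\Qp)$. Each element of either image has a preimage whose norm is larger by at most a constant factor, independent of $x$.
\end{prop}

\begin{proof}
The maps vary continuously in the operator norm. By the open mapping theorem and successive approximation, it suffices to prove exactness at $y$. We first show that $H^i(\cC_y)\cong H^i(G,\ad\rho_y)$. For this we return to the $\pi$-disc, and write $\g$ for $\End D_y$.

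By \cite{Liu08}, Galois cohomology is computed by the Herr complex of $\g$ over the Robba ring. This is the colimit over $i$ of the Herr complexes on the half-open annuli with the same inner radius as $\varphi^{-i}(\cU)$. By Mayer--Vietoris each of these is quasi-isomorphic to
\[
R\Gamma\bigl(\Gamma,\ \g(\varphi^{-i}\cU)\xrightarrow{\varphi-1}\g(\varphi^{-i}\cA')\bigr),
\]
and the transition maps are homotopic to $\varphi$.

On sections over a $\Gamma_1$-stable affinoid, the cohomology of $\Gamma_1$ is the $\Gamma_1$-invariant part of logarithmic de Rham cohomology. Two maps which differ by parallel transport agree on de Rham cohomology, since Taylor's formula gives a homotopy. So over each affinoid of Lemma \ref{lem:cover}, and over their intersections, $\sigma\in\mu_p$ acts trivially on the cohomology of $\Gamma_1$. Over the whole annulus it acts unipotently, hence trivially. Thus only the $\mu_p$-invariants contribute, and the transition maps are quasi-isomorphisms. We may therefore take $i=0$. On $\cU$, \eqref{eq:move} shows that all of $\Gamma_1$ acts by parallel transport, so the complex for $i=0$ has the same cohomology as $\cC_y$.

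In particular $H^2(\cC_y)=0$. The $(\varphi,\Gamma)$-module $D$ can be recovered from $\cM$, its connection and its Frobenius. So the kernel of $T\to H^1(\cC_y)$ is contained in that of the surjection $T\to H^1(G,\ad\rho_y)$. Counting dimensions, $T\to H^1(\cC_y)$ is surjective.
\end{proof}

\section{Fuchsian systems}\label{sec:fuchsian}

In this section we consider connections of rank $n$ on $\PP^1_{\Qp}$ with logarithmic poles at $0$, $1$ and $\infty$. Their exponents are the eigenvalues of their residues, and $I$ always refers to the Gauss norm with centre $0$ and radius $1$. Put $d=(n-1)(n-2)/2\ge1$.

\subsection{Frobenius contracts volume}
For $u=(a_1,\dots,a_n,\lambda_1,\dots,\lambda_{n-1})\in\Zp^{2n-1}$, define $\lambda_n$ by $\sum\lambda_i=(p-1)\sum a_i$. Let $M(u)$ be the set of isomorphism classes of connections with exponents $a_i$ at $0$, $\lambda_i$ at $1$, and $-pa_i$ at $\infty$. The underlying bundles have degree $0$.

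Call $u$ \emph{generic} if $1$ and its coordinates are linearly independent over $\Q$. The exponents of a subconnection have integral sum, so for generic $u$ all members of $M(u)$ are absolutely irreducible. The moduli space of stable connections with regular semisimple residues is smooth of relative dimension $2d$ over the space of exponents, and carries a relative symplectic form $\omega$ (see \cite{Ina13}). So for generic $u$, $M(u)$ is a $\Qp$-analytic manifold with the measure $|\omega^d|$. Let $V(u,\eps)$ be the measure of the subset where $I\le\eps$. Elementary modifications at the poles shift the exponents by integers and preserve $\omega$ and $I$. In particular $V(u,\eps)$ depends only on $u$ modulo $\Z^{2n-1}$.

The form $\omega$ is the cup product of Kodaira--Spencer classes, and we shall need its \v Cech description. Consider a family of connections with fixed exponents, and vector fields $\partial_1,\partial_2$ on the base. A local basis $e$ determines lifts $\partial_i^e$ of the $\partial_i$ which kill $e$; put $\eta_i^e=[\partial_i^e,\nabla]$. For two bases $e,e'$ put $b_i=\partial_i^e-\partial_i^{e'}$, so that $\eta_i^{e'}=\eta_i^e+\nabla b_i$, and define
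\[
\langle e,e'\rangle=\tr(b_1\eta_2^{e'}-b_2\eta_1^e).
\]
Modulo exact forms we have $\langle e,e''\rangle=\langle e,e'\rangle+\langle e',e''\rangle$. Cover $\PP^1$ by $W_0=\{|z-1|\ge1\}$ and $W_1=\{|z|=1\}$. Choose bases $e_0,e_1$ over $W_0,W_1$ in which the residues are constant diagonal matrices. Then
\[
\omega(\partial_1,\partial_2)=\Res\langle e_0,e_1\rangle,
\]
where $\Res\colon\Omega^1(W_0\cap W_1)\to H^1(\PP^1,\Omega^1)=\Qp$ is the boundary map, which kills exact forms.

Let $\tau\colon\Zp^{2n-1}\to\Zp^{2n-1}$ be the shift map, which deletes the lowest digit of each coordinate. Put $\eps_0=(\log p)/2p^2$.

\begin{lem}\label{lem:contract}
If $u$ is generic and $\eps\le\eps_0$, then $V(u,\eps)\le p^{-d}\,V(\tau u,p\eps)$.
\end{lem}

\begin{proof}
We may assume that $u=p\cdot\tau u$. The maps $f_0(z)=z^p$ and $f_1(z)=1+(z-1)^p$ preserve $W_0$ and $W_1$ respectively, and they are congruent modulo $p$. Let $E'\in M(\tau u)$ have $I(E')\le p\eps$. Parallel transport glues $f_0^*E'|_{W_0}$ and $f_1^*E'|_{W_1}$, and by GAGA we obtain $\Phi(E')\in M(u)$. The construction works in families, so $\Phi$ is analytic.

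Every $E\in M(u)$ with $I(E)\le\eps$ is in the image of $\Phi$. Indeed, the covering group $\mu_p$ of $f_i$ acts on $E|_{W_i}$ by Taylor series, which converge because the Shilov boundary of $W_i$ is the Gauss point. It acts trivially on the fibres at its fixed points, since the exponents are divisible by $p$. So $E|_{W_i}=f_i^*E_i'$, and $I(E_i')\le p\eps$ by Proposition \ref{prop:facts}(3). Over $W_0\cap W_1$ we have $f_1^*E_0'\cong f_0^*E_0'\cong f_1^*E_1'$. By the same proposition this isomorphism is $\mu_p$-equivariant, so it descends and glues $E_0'$ to $E_1'$.

It now suffices to show that $\Phi^*\omega=p\omega$. With $e_0,e_1$ as above for a family $E'$, we have
\[
\Phi^*\omega(\partial_1,\partial_2)=\Res\langle f_0^*e_0,f_0^*e_1\rangle+\Res\langle f_0^*e_1,f_1^*e_1\rangle .
\]
The first term is $p\,\omega(\partial_1,\partial_2)$, because $f_0$ has degree $p$. For the second, put $f_\alpha=(1-\alpha)f_0+\alpha f_1$ with $|\alpha|\le1$, and write $\nabla e_1=e_1N\,dz$. Under parallel transport, the logarithmic derivative in $\alpha$ of the basis $f_\alpha^*e_1$ is $(f_1-f_0)f_\alpha^*N$. In this basis $\eta_i=f_\alpha^*(\partial_iN)\,df_\alpha$. By additivity, the derivative of $\Res\langle f_0^*e_1,f_\alpha^*e_1\rangle$ is therefore the residue of
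\[
(f_1-f_0)\,f_\alpha^*\tr(\partial_1N\,\partial_2N-\partial_2N\,\partial_1N)\,df_\alpha=0 .
\]
So the second term vanishes.
\end{proof}

\begin{lem}\label{lem:bounded}
There is a ball $\cG\subset\Zp^{2n-1}$ such that $V(u,\eps_0)$ is bounded for generic $u\in\cG$.
\end{lem}

\begin{proof}
Choose $\cG$ with the following two properties. For $u\in\cG$ the exponents at each pole are distinct; and for $0<l<n$, no sum formed by taking $l$ exponents from each pole is an integer in $[-n^2,0]$.

Let $u\in\cG$ be generic, and let $E\in M(u)$ have $I(E)\le\eps_0$. Then $d/dz$ is topologically nilpotent at the Gauss point, so it preserves a lattice there. Taking a reflexive extension, we extend $E$ to a vector bundle with logarithmic connection on $\PP^1_{\Zp}$. By Langton's theorem for connections \cite[\S5]{Lan14}, we may assume that its special fibre is a semistable connection. Write the special fibre as $\bigoplus\cO(k_i)$ with $k_1\ge\dots\ge k_n$. The logarithmic differentials have degree $1$, so a gap $k_i-k_{i+1}\ge2$ would give a destabilising subconnection. Hence $\|k_i\|\le n$ for all $i$.

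The connections over $\Zp$ satisfying this bound are parametrised by the $\Zp$-points of a scheme of finite type. Those whose exponents are given by a point of $\cG$, generic or not, thus form a compact family. Their generic fibres are stable, because a subconnection of non-negative degree would have degree at most $n^2$, contrary to the choice of $\cG$. So all our $E$ lie in one compact subset of the smooth family of moduli spaces. The fibres of this subset have bounded measure.
\end{proof}

\subsection{A measure estimate}
Fix $k\in\Z^n$. Let $\cN_k$ be the $\Qp$-analytic manifold of Fuchsian systems
\[
\nabla=d+\Lambda_0\frac{dz}z+(\Lambda_\infty-\Lambda_0)\frac{dz}{z-1},\qquad\Lambda_0,\Lambda_\infty\in M_n(\Qp),
\]
subject to the following conditions. Each of $\Lambda_0$, $\Lambda_\infty$ and $\Lambda_\infty-\Lambda_0$ has distinct eigenvalues in $\Zp$, and these are ordered. If $\Lambda_0$ has eigenvalues $a_i$, then $\Lambda_\infty$ has eigenvalues $pa_i+k_i$. Up to the orderings, $\cN_k$ is open in the $\Qp$-points of a smooth irreducible variety. Fix a smooth measure $\vol$ on it.

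\begin{prop}\label{prop:fuchsian}
For each compact open $\cK\subset\cN_k$ there are $c,C>0$ such that $\vol\{E\in\cK:I(E)\le\eps\}\le C\eps^c$ for all $\eps>0$.
\end{prop}

\begin{proof}
We may take $\eps=\eps_0p^{-N}$. Call $u$ good if it is generic and $\tau^ju\in\cG$ for some $j$ with $N/2\le j\le N$. The digits of $u$ are independent, so the $u$ which are not good have measure at most $Cp^{-cN}$. For good $u$, Lemmas \ref{lem:contract} and \ref{lem:bounded} give $V(u,\eps)\le Cp^{-dN/2}$.

The eigenvalues define a map $u\colon\cN_k\to\Zp^{2n-1}$. Choose $n^2$ words in $\Lambda_0,\Lambda_\infty$ which form a basis of $M_n$ at a general point. Where their determinant is non-zero, $u$ is a submersion. There the quotient of a generic fibre by $\PGL_n(\Qp)$ is identified, by elementary modifications, with an open subset of $M(u)$. The product of $|du|$, $|\omega^d|$ and Haar measure on $\PGL_n(\Qp)$ is a measure whose density is, locally on $\cK$, the absolute value of a non-zero algebraic function.

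Let $\cK_\nu\subset\cK$ be the set on which the determinant, this density and the norm of $du_1\wedge\dots\wedge du_{2n-1}$ are all at least $\nu$. Its complement lies in a union of sublevel sets of non-zero analytic functions, so it has volume at most $C\nu^c$. If $g\in\PGL_n(\Qp)$ carries one point of $\cK_\nu$ to another, then looking at the words shows that $|\Ad g|\le C/\nu$. Such $g$ have Haar measure at most $C\nu^{-C}$. Finally, the image of $\vol|_{\cK_\nu}$ under $u$ has density at most $C\nu^{-C}$. The volume to be estimated is therefore at most
\[
C\nu^c+C\nu^{-C}\bigl(p^{-dN/2}+p^{-cN}\bigr).
\]
Take $\nu$ to be a small power of $p^{-N}$.
\end{proof}

\section{The exponents are almost always non-resonant}\label{sec:exponents}

We return to the notation of section \ref{sec:descent}. For $x\in\Sigma$, let $a(x)$ be the exponent of $\cM_x|_{\cA}$ defined by \eqref{eq:exponent} and the basis $e$. Each of its digits is a locally constant function on $\Sigma$. The aim of this section is Proposition \ref{prop:nonres}.

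For $c>0$, let $\Sigma_c$ be the set of $x\in\Sigma$ whose Sen weights satisfy
\[
|\lambda_i-\lambda_k-j|\ge c(1+\|j\|)^{-2}\qquad\text{for all }i\ne k\text{ and }j\in\Z .
\]

\begin{lem}\label{lem:sen}
Almost every point of $\Sigma$ lies in some $\Sigma_c$.
\end{lem}

\begin{proof}
The polynomials with roots in $\Zp$ which violate the condition for every $c$ form a null set. So it is enough to know that the Sen polynomial is a submersion at one point of each component of the generic fibre. Each component contains regular crystalline points \cite{BIP23b}, and hence crystalline points all of whose refinements are regular and non-critical (\cite{Che13}, \cite{Nak14}). At such a point, trianguline deformations realise every first order deformation of the weights \cite[\S2.3]{BC09}.
\end{proof}

\subsection{Approximate normal forms}
We argue with sequences, in the manner of Robinson's asymptotic numbers. Consider a sequence of pairs $(x,q)$ with $x\in\Sigma$ and $q=p^h\to\infty$, and fix a non-principal ultrafilter on its index set. All statements are understood along this ultrafilter.

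A sequence of numbers, matrices or functions is \emph{moderate} if its norm is at most $q^C$ for some $C$. It is \emph{negligible} if its norm is at most $q^{-C}$ for every $C$. We write $\approx$ for equality up to negligible terms. Let $\kk$ be the field of moderate sequences in $\Qp$ modulo negligible ones.

To \emph{shrink} $\cA$ means to replace it by a fixed closed annulus of positive width in its interior, changing $\cA'$ and $\cU$ accordingly. We do this a bounded number of times. So the annuli can be chosen in advance, and we may assume that Proposition \ref{prop:exact} holds for all of them.

We use two remarks repeatedly. First, if $J/h\to\infty$, then the terms $z^j$ with $\|j\|>J$ of a moderate function on an annulus have negligible sum on any smaller annulus. Second, given finitely many negligible sequences, we can choose $J$ with $J/h\to\infty$ so slowly that they stay negligible after multiplication by $p^{CJ}$, for every $C$. We then say that $J$ is \emph{slow}.

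\begin{lem}\label{lem:normal}
After shrinking $\cA$ there is a basis $f=eS$ of $\cM_x(\cA)$, with $S$ and $S^{-1}$ moderate, in which the matrix of $\theta=z\,d/dz$ is $\approx\Lambda$ for a moderate $\Lambda\in M_n(\Qp)$. It has the following properties.
\begin{enumerate}
\item The eigenvalues of $\Lambda$ are congruent modulo $q$ to $a_i(x)+m_i$, for integers $m_i=O(h)$.
\item For some $J$ with $J/h\to\infty$, the operators $j+\ad\Lambda$ and $j+p\ad\Lambda$ have uniformly moderate inverses for $0<\|j\|\le J$.
\item Suppose that on a subannulus there is another basis, related to $e$ by a moderate matrix with moderate inverse, in which $\theta\approx\Lambda'$ with $\Lambda'$ constant. Then in some order the eigenvalues of $\Lambda$ and $\Lambda'$ differ by integers $O(h)$, up to negligible terms.
\end{enumerate}
\end{lem}

\begin{proof}
Put $f_i=P_{a_i,q}e_i$; these are moderate by \eqref{eq:calculus}. By the Fuchs theorem in rank one, $\det\cM_x$ has a basis $w$ on the interior of $\cA$ with $\theta w\in\Zp w$. Multiplying by a monomial, we may assume that $w/(e_1\wedge\dots\wedge e_n)$ has absolute value $1$ everywhere.

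The function $(f_1\wedge\dots\wedge f_n)/w$ is moderate, and involves only one class of powers of $z$ modulo $q$. So after shrinking it is $\approx$ a monomial. By \eqref{eq:exponent} it has norm at least $1$ on every circle, so it is a unit with bounded inverse. Thus $f$ is a basis and $S^{-1}$ is moderate.

By the grading, the $(k,i)$ entry of the matrix of $\theta$ involves only the $z^j$ with $j\equiv a_i-a_k\pmod q$. Write $i\sim k$ if $a_i-a_k$ is congruent modulo $q$ to an integer $O(h)$. Replace $f_i$ by $z^{m_i}f_i$, with $m_i=O(h)$ chosen so that $a_i+m_i$ modulo $q$ is constant on each equivalence class. After shrinking, the entries with $i\sim k$ are $\approx$ constant and the others are negligible. This defines a block diagonal matrix $\Lambda$.

Let $\alpha$ be an eigenvalue of the block containing $i$, and put $b=a_i+m_i$. There is a section $g$ in the image of $P_{b,q}$ which is not negligible, but has $(\theta-\alpha)g\approx0$. If $|\alpha-b|>|q|$, then $(\theta-\alpha)^{-1}P_{b,q}$ is moderate by \eqref{eq:calculus}, a contradiction. This proves (1).

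Take $J<q$, smaller than $\|j\|$ for every integer $j\equiv a_i+m_i-a_k-m_k\pmod q$ with $i\not\sim k$. By (1), the eigenvalues of the operators in (2) then have absolute value greater than $|pq|$. So (2) follows from Cramer's rule.

For (3), let $\sum S_jz^j$ be the change of basis, so that $(j+\Lambda)S_j\approx S_j\Lambda'$ for $\|j\|\le J$ with $J$ slow. For each pair of eigenvalues $\alpha,\alpha'$ there is at most one such $j$ with $|j+\alpha-\alpha'|<1/2J$. So up to a negligible error there are at most $n^2$ terms, each with $j=O(h)$. Over the algebraic closure of $\kk$, the matrix $S_j$ maps the generalised $\alpha'$-eigenspace of $\Lambda'$ to the generalised $(\alpha'-j)$-eigenspace of $\Lambda$. The determinant of $\sum S_jz^j$ is not negligible. Hence each class of eigenvalues, modulo integers $O(h)$, has the same multiplicity for $\Lambda$ as for $\Lambda'$.
\end{proof}

Put $H=M_n(\kk)/[\Lambda,M_n(\kk)]$. Under the trace pairing it is dual to the centraliser of $\Lambda$ in $M_n(\kk)$. Write a moderate $\eta\in(\g\otimes\Omega)(\cA)$ in the basis $f$ as $\sum\eta_jz^j\,dz/z$, and let $R(\eta)\in H$ be the class of $\eta_0$. By Lemma \ref{lem:normal}(2), $R(\eta)=0$ if and only if $\eta\approx\nabla b$ on a smaller annulus, with $b$ moderate.

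By Lemma \ref{lem:normal}(1) and Newton interpolation we have $|\binom{\pm\Lambda}k|\le q^Cp^{k/q}$. So with $\psi$ as in \eqref{eq:phi}, the matrices $(1+\psi)^{\pm\Lambda}$ are moderate. In the basis $f'=\varphi^*f\cdot(1+\psi)^{-\Lambda}$ over $\cA'$ we have $\theta\approx p\Lambda$. This gives in the same way a map $R'$ from moderate forms on $\cA'$ to $H$, with the same description of its kernel. Pairing with the centraliser shows that $R'(\varphi^*\eta)=pR(\eta)$, since $\varphi^*$ multiplies residues by $p$.

\subsection{Transversality}

\begin{lem}\label{lem:onto}
Suppose that all the points $x$ lie in one $\Sigma_c$. Then $R\circ\KS\colon T\otimes\kk\to H$ is surjective.
\end{lem}

\begin{proof}
We first show that $(R,R')$ maps the moderate elements of $(\g\otimes\Omega)(\cU)$ onto $H\times H$. If not, duality gives moderate sections $U$ and $U'$ of $\g$ over $\cA$ and $\cA'$ with the following properties. They are constant in the bases $f$ and $f'$, they are not both negligible, we have $\nabla U\approx0$ and $\nabla U'\approx0$, and the functional
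\[
\eta\longmapsto\Res_{\cA}\tr(U\eta)-\Res_{\cA'}\tr(U'\eta)
\]
on $(\g\otimes\Omega)(\cU)$ has negligible norm.

Work in the basis $e$, and let $J$ be slow. Taking for $\eta$ a constant matrix times $z^j\,dz$, we see that the truncations of $U$ and $U'$ to degrees $\|j\|\le J$ differ by a function which is negligible on $\cU$. Let $W$ be the truncation of $U$. After shrinking, $W\approx U$ on $\cA$ and $W\approx U'$ on $\cA'$. By the maximum principle, $W$ is moderate and $\nabla W\approx0$ on $\cU$. Taking for $\eta$ a constant matrix times $dz/(z-1)$ gives $W(1)\approx0$.

Now expand $W=\sum W_j(z-1)^j$, and let $\Theta$ be the Sen operator. Up to a negligible error, $(j+\ad\Theta)W_j$ is a combination of the earlier $W_i$ with bounded coefficients. For $\alpha\in\Zp$ we have
\[
\sum_{1\le j\le J'}v(j+\alpha)\le J'+\max_{1\le j\le J'}v(j+\alpha).
\]
Since $x\in\Sigma_c$, it follows that the product of the norms of $(j+\ad\Theta)^{-1}$ for $1\le j\le J'$ is at most $p^{CJ'}$. So for slow $J'$ we have $W\approx(z-1)^{J'}W'$ on $\cU$, with $W'$ holomorphic. Then $W'$ is moderate on the inner boundary circle and negligible on the outer one. By logarithmic convexity $W'$ is negligible on $|z|=1$, and so is $W$. By convexity again, $W$ is negligible on every interior circle. This contradicts the choice of $U$ and $U'$.

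Given $\xi\in H$, we can now choose a moderate $\eta$ with $R(\eta)=\xi$ and $R'(\eta)=p\xi$. Then $R'((\varphi-1)\eta)=0$, so after shrinking, $\eta$ is the first component of a moderate $1$-cochain of $\cC_x$ whose coboundary is negligible. By Proposition \ref{prop:exact}, $\eta\approx\KS(\partial)+\nabla b$ with $\partial\in T$ and $b$ moderate. Hence $\xi=R(\KS(\partial))$.
\end{proof}

\begin{prop}\label{prop:nonres}
For almost every $x\in\Sigma$, the exponent $a(x)$ is non-resonant.
\end{prop}

\begin{proof}
Fix $c$, and give $B(\Qp)$ measure $1$. For $q=p^h$, let $E_q$ be the set of $x\in\Sigma_c$ such that $v(a_i(x)-a_k(x)-j)\ge h^2$ for some $i\ne k$ and $\|j\|\le q$. A point of $\Sigma_c$ which lies in only finitely many $E_q$ has non-resonant exponent. By Lemma \ref{lem:sen} and the Borel--Cantelli lemma, it suffices to show that $E_q$ has measure at most $1/q$ for large $q$.

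Suppose that this fails for infinitely many $q$. The balls in which $E_q$ has density less than $1/q$ together contain at most measure $1/q$ of $E_q$. So for each such $q$ we can choose $x\in E_q$ such that $E_q$ has density at least $1/q$ in every ball about $x$. Apply Lemma \ref{lem:normal} to this sequence.

For $x'$ within distance $q^{-C_0}$ of $x$, consider $\cM_{x'}$ in a basis $eS(1+b)$, where $b=\sum_{0<\|j\|\le J}b_jz^j$. If $C_0$ is large, then by Lemma \ref{lem:normal}(2) and the implicit function theorem we can choose $b$, analytic in $x'$ and of norm less than $1$, so that the matrix of $\theta$ has no terms of degree $0<\|j\|\le J$. After shrinking, this matrix is $\approx$ its constant term $\Lambda(x')$. We have $\Lambda(x)\approx\Lambda$, and the derivative of $\Lambda(x')$ at $x$ induces $R\circ\KS$.

By Lemma \ref{lem:onto}, the differential at $(x,1)$ of the map $(x',g)\mapsto g^{-1}\Lambda(x')g$ has a moderate right inverse. Fix a large $C_1$, and restrict this map to the product of the balls of radius $q^{-C_1}$ about $x$ and $1$. It carries normalised Haar measure to a measure on $M_n(\Qp)$ which has moderate density and is supported on moderate matrices.

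For $j\in\Z$ and a matrix with eigenvalues $\alpha_i$, put $F_j=\prod_{i\ne k}(\alpha_i-\alpha_k-j)$. This is an invariant polynomial of degree $n(n-1)$ in the matrix entries, and its leading form is non-zero modulo $p$. Hence the proportion of $x'$ in our ball with $|F_j(\Lambda(x'))|\le\eps$ is at most $q^C\eps^{c'}$, for some $c'>0$, uniformly in $j$. To reach a contradiction it is therefore enough to prove that
\begin{equation}\label{eq:small}
\min_{\|j\|\le2q}|F_j(\Lambda(x'))|\approx0
\end{equation}
for every sequence of points $x'\in E_q$ in these balls.

Choose a slow $J''\le h^2$ and put $Q=p^{J''}$. The basis $eS(1+b)$ satisfies the hypotheses of Lemma \ref{lem:normal}(3) for the sequence $(x',Q)$. By parts (1) and (3) of that lemma, the eigenvalues of $\Lambda(x')$ are congruent modulo $Q$ to the $a_i(x')$, up to integers $O(J'')$. Since $x'\in E_q$, two of them differ by an integer $j$ with $\|j\|\le2q$, up to an error of size $|Q|\approx0$. This proves \eqref{eq:small}.
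\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We now combine the results of the last two sections.

\begin{prop}\label{prop:density}
Let $x\in\Sigma$ have non-resonant exponent and distinct Sen weights. Then $\Sigma$ has density zero at $x$.
\end{prop}

\begin{proof}
We work on the interiors of the original annuli $\cA$, $\cA'$ and $\cU$. By the Fuchs theorem, $\cM_x$ has a basis $f$ over $\cA$ in which $\theta=\diag(a)$. In the basis $f'=\varphi^*f\cdot(1+\psi)^{-\diag(a)}$ over $\cA'$ we have $\theta=\diag(pa)$. Use $f$ and $f'$ to glue in trivial bundles on discs about $0$ and $\infty$. This extends $\cM_x$ to a logarithmic connection on $\PP^1$.

We can make the underlying bundle trivial by multiplying the members of $f$ by powers of $z$. Indeed, some coordinate on the fibre at $0$ is non-zero on the top step of the Harder--Narasimhan filtration. The corresponding elementary modification lowers one of the largest degrees by $1$. We repeat this until all the degrees are equal, and then twist. The result is a point $E_x\in\cN_k$ for some $k$. Fix a compact open neighbourhood $\cK$ of it.

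Let $l\ge2$, and put $\cO_l=\cO(B)/\mathfrak m_x^l$. The cokernel of $\theta$ on $\End\cM_x$ over $\cA$ consists of the constant diagonal matrices. So $f$ lifts, order by order, to a basis of $\cM\otimes\cO_l$ in which $\theta=\diag(\tilde a)$ with $\tilde a\in\cO_l^n$. We can then repeat the construction of the previous paragraphs over $\cO_l$, with the same modifications. A deformation of the trivial bundle on $\PP^1$ is trivial, so we obtain an $\cO_l$-point of $\cN_k$. Lift it to an analytic map $x'\mapsto E_{x'}$ from a neighbourhood of $x$ to $\cK$, and lift the trivialisation to a basis of $\cM$ at the Gauss point $|z|=1$. In this basis the matrices of $\cM_{x'}$ and $E_{x'}$ differ by at most $C_l|x'-x|^l$. If $x'\in\Sigma$ then $I(\cM_{x'})=0$, and Lemma \ref{lem:holder} gives
\begin{equation}\label{eq:near}
I(E_{x'})\le C_l|x'-x|^{l/(2n-1)} .
\end{equation}

We claim that $(x',g)\mapsto gE_{x'}g^{-1}$ is a submersion from $B(\Qp)\times\GL_n(\Qp)$ to $\cN_k$ at $(x,1)$. Take a first order deformation of $E_x$ in $\cN_k$. By non-resonance it is diagonal and constant in suitable bases on the two discs. Its exponents satisfy the relation defining $\cN_k$, so the Frobenius of $\cM_x$ lifts to it. It thus gives a $1$-cocycle of $\cC_x$ on a shrunken annulus. By Proposition \ref{prop:exact}, it is isomorphic there to the deformation of $\cM_x$ along some vector of $T$. On $\cA$ and $\cA'$ this isomorphism is constant and diagonal in the diagonalising bases, so it extends over the two discs. It is then given by a constant matrix, which proves the claim.

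So near $(x,1)$, the preimage of a subset of $\cN_k$ has measure at most a constant times its volume. Let $c$ be the exponent given by Proposition \ref{prop:fuchsian} for $\cK$; it does not depend on $l$. Since $I$ is invariant under conjugation, \eqref{eq:near} shows that for small $r$ the points of $\Sigma$ within distance $r$ of $x$ have measure at most $C_lr^{cl/(2n-1)}$. Choose $l$ with $cl/(2n-1)>2n^2$.
\end{proof}

\begin{thm}\label{thm:main}
Let $p$ be a prime and let $n\ge3$. Consider the class of representations $G\to\GL_n(\Zpbar)$ which become semistable over a tamely ramified extension or, if $p>n+1$, the class of all de Rham representations.
\begin{enumerate}
\item The representations $G\to\GL_n(\Zp)$ which are $p$-adic limits of members of this class form a null set.
\item Among the homomorphisms $G\to\GL_n(\Z/p^m)$ which lift to $\GL_n(\Zp)$, the proportion having a lift in this class tends to $0$ as $m\to\infty$.
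\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem:sen} and Propositions \ref{prop:nonres} and \ref{prop:density}, the closed set $\Sigma$ has density zero at almost all of its points. By the Lebesgue density theorem it is null. The limits in $X^\circ$ are covered by countably many of the neighbourhoods $B(\Qp)$, which proves (1).

For (2) we use Oesterl\'e's theorem \cite{Oes82}. It says that if $Y$ is a closed analytic subset of $\Zp^N$ of dimension at most $e$, then $p^{-me}\#(Y\bmod p^m)$ converges to the canonical $e$-dimensional measure $\mu(Y)$, which is finite. We apply it with $e=2n^2$ to open and closed subsets of $X$, using presentations of the lifting rings. The measure $\mu$ is carried by $X^\circ$, where it is locally equivalent to Haar measure. In particular $\mu(X)>0$.

Let $X_l$ be the set of $\rho\in X$ whose reduction modulo $p^l$ has a lift in the class. These sets are open and closed, they decrease with $l$, and their intersection is the set of limits. So $\mu(X_l)\to0$ by (1). For each $l$ we have
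\[
\limsup_{m\to\infty}\frac{\#(X_m\bmod p^m)}{\#(X\bmod p^m)}\le\frac{\mu(X_l)}{\mu(X)},
\]
and (2) follows.
\end{proof}

\begin{rem}
Some lower bound on $n$ is necessary, since for $n=1$ the limits of crystalline characters form an open set. For $n=2$ we have $d=0$, and Lemma \ref{lem:contract} gives no contraction. When $p\le n+1$ we prove nothing about lifts with wildly ramified Weil--Deligne representation. Their limits need not be Dwork modules, and to treat them one would need a version of section \ref{sec:fuchsian} with irregular singularities.
\end{rem}

\end{document}
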